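# Universally defining ℤ in ℚ with three quantifiers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that there is a polynomial $F\in\mathbb Z[X,Y_1,Y_2,Y_3]$ such that a rational number $x$ is an integer if and only if $F(x,Y_1,Y_2,Y_3)$ has no rational zero. The best previous definition used seven quantifiers, and one quantifier is known to be impossible. Our definition comes from three explicit pencils of K3 surfaces. In each, a reciprocity obstruction to rational points disappears exactly when the parameter has a suitable prime in its denominator. The proof uses the recent 2-converse theorem for elliptic curves. Using only published results, we also show that four quantifiers suffice for every ring of $S$-integers in every global field.

## 1. Introduction

Koenigsmann [Ko] proved that $\mathbb Z$ has a universal definition in $\mathbb Q$: for some $m$ and some polynomial $F$,
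$$\mathbb Z=\{x\in\mathbb Q:\ \forall y_1,\dots,y_m\in\mathbb Q\quad F(x,y_1,\dots,y_m)\ne0\}.$$
Park [Pa] and Eisenträger–Morrison [EM] extended this to other global fields. Koenigsmann's method gave $m=418$. This was lowered to 37 by Daans [Da1], to 32 by Zhang–Sun [ZS], and to 10, for all global fields, by Daans [Da2]. Daans also proved that $m\ge2$ and asked for the least possible $m$ [Da2, Theorem 2.6, Question 5.7]. The best previous bound known to us is $m=7$, due to Sun [Su2].

In 2026 Hilbert's tenth problem over $\mathbb Q$ was solved negatively [O1], and $\mathbb Z$ was shown to be existentially definable in $\mathbb Q$ [C+, BB]. Sun [Su4] gave such a definition with 26 unknowns. These results do not improve the bound on $m$.

We determine the least $m$ up to one.

**Theorem A.** *There is $F\in\mathbb Z[X,Y_1,Y_2,Y_3]$ such that*
$$\mathbb Z=\{x\in\mathbb Q:\ \forall y_1,y_2,y_3\in\mathbb Q\quad F(x,y_1,y_2,y_3)\neq0\}.$$
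*Hence the answer to Daans's question is 2 or 3.*

Three is also the number of quantifiers used in [Da2] to define a single valuation ring. We do not decide between 2 and 3. As noted in [Da2, §2], there is no known method for showing that a given Diophantine set needs more than two quantifiers.

**Theorem B.** *Let $K$ be a global field of any characteristic and $S$ a finite set of finite places. There is $F\in K[X,Y_1,\dots,Y_4]$ such that*
$$\mathcal O_S=\{x\in K:\ \forall y\in K^4\quad F(x,y)\ne0\}.$$

Theorem A follows from an exact solubility criterion. Let $\mathcal P=\{2,3,5,7,19,73,97,193\}$. Call $t\in\mathbb Q$ *admissible* if it is integral at the primes of $\mathcal P$ and
$$t\equiv0\ (2),\quad t\equiv 2\ (5),\quad t\equiv1\ (3\cdot7\cdot19),\quad t\equiv32\ (73^2),\quad t\equiv14\ (97^2),\quad t\equiv52\ (193^2).$$

**Theorem C.** *Let $t$ be admissible and let $(b,c)$ be one of $(73,-95)$, $(193,-35)$, $(73\cdot193,-35)$. The equation*
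$$z^2=-bc\,(u^2-b)\bigl(t^2u^2-b(t^2-2)\bigr)(w^2-c)(w^2+96c)\tag{1.1}$$
*has a solution $(u,w,z)\in\mathbb Q^3$ if and only if $\left(\frac bp\right)=1$ for some prime $p$ dividing the denominator of $t$.*

**Method and credit.** The definitions of Koenigsmann and Daans use Hilbert reciprocity to select a prime, and then spend further quantifiers testing $x$ at that prime. Here reciprocity is itself the obstruction to solving the equation, and a pole of any order can remove it.

Poonen [Po] used Brauer–Manin obstructions to show that the non-squares form a Diophantine set. Kummer surfaces appear in [KPV, Su4], following [O1], where *local* obstructions exclude poles of odd order. Our construction of points follows the strategy of Skorobogatov–Swinnerton-Dyer [SS] and Harpaz–Skorobogatov [HS], changing Selmer groups one prime at a time as in Mazur–Rubin [MR]. The use of $s^2-s-a$ to treat all characteristics together comes from [Da1, Da2].

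**Dependence on recent work.** Theorem A and the "if" part of Theorem C use statement (E3) below, which comes from a 2026 preprint. That statement would also follow from the finiteness of Tate–Shafarevich groups. Theorem B is independent of it.

## 2. Quoted results

Let $K$ be a global field. Call a subset of $K^n$ an *$\exists_m$-set* if it is defined by $m$ existential quantifiers followed by a Boolean combination of polynomial equations over $K$. Finite unions of $\exists_m$-sets are $\exists_m$-sets.

**(D1)** [Da2, Proposition 2.2] For $m\geq 1$, every $\exists_m$-set has the form $\{x:\exists y\in K^m\ F(x,y)=0\}$ for a single polynomial $F$.

**(D2)** [Da2, Proposition 4.2] For every finite place $v$, the valuation ring $\mathcal O_v\subset K$ is an $\exists_3$-set. Hence so is $\{x:v(x)<0\}=\{x\ne0:(\varpi x)^{-1}\in\mathcal O_v\}$, where $v(\varpi)=1$.

For an elliptic curve $E/\mathbb Q$, let $r_2(E)$ be the corank of its $2^\infty$-Selmer group. Let $W(E)=\prod_vW_v(E)$ be its root number and $\mathrm{Sha}(E)$ its Tate–Shafarevich group.

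**(E1)** (Monsky [Mo]) $(-1)^{r_2(E)}=W(E)$.

**(E2)** (Cassels [Ca]) If $\mathrm{Sha}(E)$ is finite, then $\dim_{\mathbb F_2}\mathrm{Sha}(E)[2]$ is even.

**(E3)** (2-converse [O2]) If $E(\mathbb Q)[2]\neq0$ and $r_2(E)=1$, then $E(\mathbb Q)$ has rank 1 and $\mathrm{Sha}(E)$ is finite.

## 3. Two-descent

Put $G=\mathbb Q^\times/\mathbb Q^{\times2}$ and $G_v=\mathbb Q_v^\times/\mathbb Q_v^{\times2}$. We write $\sim$ for equality modulo squares and $(\ ,\ )_v$ for the Hilbert symbol. At an odd prime, a class is *even* or *odd* according to its valuation.

For a finite set $\Sigma\supseteq\{\infty,2\}$ of places, let $U_\Sigma\subset G$ be generated by $-1$ and the primes in $\Sigma$. Dirichlet's theorem gives two facts.

* Every character of $U_\Sigma$ is the Legendre symbol of infinitely many primes.
* Every element of $\prod_{v\in\Sigma}G_v$ is the image of an element of $qU_\Sigma$, for some prime $q\notin\Sigma$.

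For $\lambda\ne0,1$ and $e\neq0$ let
$$E(\lambda,e):\quad Y^2=X(X-e)(X-\lambda e).$$
The descent map $\delta(X,Y)=(X,\,X-e)$ extends to a homomorphism to pairs of square classes, whose kernel is the group of doubles [Si, X.1.4]. Let $L_v(\lambda,e)\subset G_v^2$ be its image over $\mathbb Q_v$. This depends only on the square class of $e$.

Let $V=\mathbb F_2^2$. For $\tau=(\tau_1,\tau_2)\in V$ put
$$g^\tau=(g^{\tau_1},g^{\tau_2}),\qquad \pi_\tau(\beta,\eta)=\beta^{\tau_2}\eta^{\tau_1}.$$
For $\tau\neq0$, the kernel of $\pi_\tau$ consists of the pairs $g^\tau$. The images of the 2-torsion points under $\delta$ are
$$\delta_e(0,0)=(1,1),\quad\delta_e(0,1)=(\lambda,-e),\quad\delta_e(1,0)=(e,1-\lambda),\quad\delta_e(1,1)=(\lambda e,(\lambda-1)e).\tag{3.1}$$
Thus $\delta_{ge}(\tau)=g^\tau\delta_e(\tau)$. For the three nonzero $\tau$, the class $\theta_\tau=\pi_\tau(\delta_e(\tau))$ is $\lambda$, $1-\lambda$ and $\lambda(\lambda-1)$ respectively.

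Let $p$ be an odd prime at which $\lambda$ and $1-\lambda$ are units. We use the following standard facts.

* If $e$ is even, $L_p(\lambda,e)$ consists of the four pairs of even classes.
* If $e$ is odd, $L_p(\lambda,e)$ consists of the four elements (3.1), and $\delta_e(\tau)$ has valuation vector $\tau$ modulo 2.
* In both cases $W_p(E(\lambda,e))=(-1,e)_p$.

At a prime of multiplicative reduction, $W_p$ is $-1$ in the split case and $+1$ in the non-split case.

**Lemma 3.1.** *Let $(\beta,\eta),(\beta',\eta')\in L_v(\lambda,e)$. Then*
$$(\lambda\beta,(1-\lambda)\eta)_v=1,\tag{3.2}$$
$$(e,\eta)_v=(\beta,-e\eta)_v=(\beta,1-\lambda)_v,\tag{3.3}$$
$$(\beta,\eta')_v(\beta',\eta)_v=1.\tag{3.4}$$
*Moreover there is $s\in\mathbb Q_v\setminus\{0,1,1/\lambda\}$ with*
$$\beta\sim(1-s)(1-\lambda s),\qquad e\sim\beta s,\qquad\eta\sim1-\lambda s,\qquad-e\eta\sim1-1/s.\tag{3.5}$$

*Proof.* The fibres of $\delta$ over $\mathbb Q_v$ are infinite, so $(\beta,\eta)=\delta(X,Y)$ for a point with $Y\ne0$. Then $X\sim\beta$, $X-e\sim\eta$ and $X-\lambda e\sim\beta\eta$. Taking $s=e/X$ gives (3.5).

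If $A+B=C$ with $ABC\ne0$, then $(AC,BC)_v=1$. Apply this to
$$(1-\lambda)X+\lambda(X-e)=X-\lambda e,\qquad (X-\lambda e)+\lambda e=X,\qquad (X-e)+e=X.$$
We obtain (3.2), $(\eta,\lambda e\beta)_v=1$ and $(\beta\eta,\beta e)_v=1$. The first two give
$$(e,\eta)_v=(\lambda\beta,\eta)_v=(\lambda\beta,1-\lambda)_v=(\beta,1-\lambda)_v.$$
The third gives $(e,\eta)_v=(\beta,-e\eta)_v$. For (3.4), multiply the identities (3.2) for the two given elements and for their product. ∎

If $v$ is an odd prime and $\lambda$ is a unit, (3.5) shows that
$$v(s)>0\ \Rightarrow\ (\beta,\eta)=(1,1),\qquad v(s)<0\ \Rightarrow\ (\beta,\eta)=(\lambda,-e).\tag{3.6}$$

Call a pair $(\lambda,b)$ *rigid at $v$* if, for all $e$ and $\eta$, the relation $(b,\eta)\in L_v(\lambda,e)$ implies $\eta\in\{1,-e\}$. Call it *tame* at an odd prime if this relation implies that either $\eta\in\{1,-e\}$ or both $\eta$ and $e$ are even.

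**Lemma 3.2.**

(a) *$(\lambda,b)$ is rigid at $\infty$ if $\lambda<1$, at $2$ if $v_2(\lambda)\ge5$, and at an odd prime $p$ if $v_p(\lambda)\geq1$.*

(b) *Let $p$ be odd and $b$ a $p$-adic unit. Then $(\lambda,b)$ is tame at $p$ if $\lambda$ and $1-\lambda$ are units, or if $v_p(\lambda)$ is negative and even.*

*Proof.* Take $s$ as in (3.5).

(a) We need one of $1-\lambda s$ and $1-1/s$ to be a square. Over $\mathbb R$, if $1-1/s<0$ then $0<s<1$, so $\lambda s<1$. At a prime, use $v(\lambda s)+v(1/s)=v(\lambda)$. One summand is at least 3 if $v=2$, and at least 1 if $v$ is odd.

(b) Write $v=v_p$. If $v(s)<0$ or $v(\lambda s)>0$, then $\eta\in\{1,-e\}$. So assume $v(s)\ge0\ge v(\lambda s)$.

If $\lambda$ and $1-\lambda$ are units, then $s$ is a unit and $e$ is even. At least one of $1-s$ and $1-\lambda s$ is a unit, and their product is even. So $\eta$ is even.

Now let $v(\lambda)$ be negative and even. If $v(s)=0$, then $e$ and $\eta\sim1-\lambda s$ are even. If $v(s)>0$, then $\eta\sim 1-\lambda s\sim b$ is even. Since $v(\lambda s)\le0$, this forces $v(\lambda s)$ to be even. Hence $s$ and $e$ are even. ∎

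Let $\Sigma$ be a finite set containing $\infty$, $2$ and the primes at which $\lambda$ or $1-\lambda$ is not a unit. Given classes $e_v\in G_v$ for $v\in\Sigma$, put
$$\mathcal S=\{\xi\in U_\Sigma^2:\ \xi\in L_v(\lambda,e_v)\text{ for all }v\in\Sigma\}.\tag{3.7}$$
If the $e_v$ come from a single $e\in U_\Sigma$, this is the 2-Selmer group of $E(\lambda,e)$.

Adjoin a prime $q\notin\Sigma$ together with one of the two odd classes $e_q\in G_q$, and let $\mathcal S'$ be the new group. Let $\varphi_q:U_\Sigma\to\mathbb F_2$ be the Legendre symbol written additively. Applying maps coordinatewise, put
$$I=\varphi_q(\mathcal S)\subseteq V,\qquad I'=v_q(\mathcal S')\subseteq V.$$

**Lemma 3.3.** *We have $\dim\mathcal S'=\dim\mathcal S-\dim I+\dim I'$, and $\det(\tau,\tau')=0$ for all $\tau\in I$, $\tau'\in I'$. For at least one choice of $e_q$ we have $\dim\mathcal S'\le\dim\mathcal S$.*

*Proof.* The maps $\mathcal S\to I$ and $\mathcal S'\to I'$ have the same kernel, namely the elements of $\mathcal S$ that are trivial at $q$. This gives the dimension formula.

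Take two elements of $U_{\Sigma\cup\{q\}}^2$ satisfying the local conditions at $\Sigma$. Their pairing (3.4) is trivial at every place other than $q$, hence also at $q$ by reciprocity. Let $\epsilon$ be a non-square unit at $q$. The pairing of $\epsilon^\tau$ with an element of valuation vector $\tau'$ is $(-1)^{\det(\tau,\tau')}$. This proves the second assertion, and also the third when $I\ne0$.

Suppose $I=0$ and both choices $e_q$, $\epsilon e_q$ give $I'\neq0$. Take elements $\xi,\xi'$ of the two new groups with local images $\delta_{e_q}(\tau)$ and $\epsilon^{\tau'}\delta_{e_q}(\tau')$, where $\tau,\tau'\ne0$. Their pairing at $q$ is $(-1)^{\det(\tau,\tau')}$, so $\tau=\tau'$. Then $\xi\xi'\in\mathcal S$ and $\varphi_q(\xi\xi')=\tau\neq 0$, a contradiction. ∎

## 4. Rational points on a family of Kummer surfaces

Let $\lambda_1,\lambda_2\in\mathbb Q\setminus\{0,1\}$ and $b_1,b_2\in\mathbb Q^\times$. Assume:

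**(I)** The classes $-1,b_1,b_2,\lambda_1,\lambda_2$ are independent in $G$, and the group $\Gamma_0$ they generate contains neither $1-\lambda_1$ nor $1-\lambda_2$.

Put $f_i(u)=b_i(u^2-b_i)(u^2-\lambda_ib_i)$ and consider
$$\mathcal X:\quad z^2=-f_1(u)f_2(w).$$
This is an affine model of a Kummer surface.

Write $d^{(1)}=d$ and $d^{(2)}=-d$. A *local datum* at $v$ is a triple $(d_v,\eta_{1,v},\eta_{2,v})\in G_v^3$ with
$$(b_i,\eta_{i,v})\in L_v(\lambda_i,d_v^{(i)})\qquad(i=1,2).$$
Its *symbol* is $(\eta_{1,v},\eta_{2,v})_v$. Let $\Sigma_0$ consist of $\infty$, $2$ and the primes at which some $b_i$, $\lambda_i$ or $1-\lambda_i$ is not a unit.

**Theorem 4.1.**

(a) *If $\mathcal X(\mathbb Q)\neq\emptyset$, there are local data at all places whose symbols are almost all 1 and have product 1.*

(b) *Conversely, suppose there are local data at the places of $\Sigma_0$ whose symbols have product 1, and such that*
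$$\prod_{v\in\Sigma_0}W_v\bigl(E(\lambda_i,d_v^{(i)})\bigr)\,(-1,d_v^{(i)})_v=-1\qquad(i=1,2).\tag{4.1}$$
*Then $\mathcal X(\mathbb Q)\ne\emptyset$.*

*Proof of (a).* By (I), $f_i$ has no rational root. For $u\in\mathbb Q$ and $e=f_i(u)$, the point
$$X=b_i(u^2-\lambda_ib_i)^2,\qquad Y=b_i^2(1-\lambda_i)\,u\,(u^2-\lambda_ib_i)^2$$
lies on $E(\lambda_i,e)$ and has $X\sim b_i$. A rational point of $\mathcal X$ has $f_1(u)=d$ and $f_2(w)\sim-d$ for some $d\in\mathbb Q^\times$. It therefore gives global classes $d,\eta_1,\eta_2$ that form a local datum at every place. Hilbert reciprocity finishes the proof.

*Proof of (b).* We construct a global twist $d$ for which both curves have a small Selmer group containing a class with first coordinate $b_i$.

**Step 1: auxiliary primes.** Let
$$\Gamma=\langle\Gamma_0,1-\lambda_1,1-\lambda_2\rangle,\qquad N=\langle b_1\lambda_1,b_2\lambda_2\rangle.$$
For each character $\chi$ of $\Gamma/N$, choose a prime $q\notin\Sigma_0$ whose Legendre symbol on $\Gamma$ is $\chi$. An element of $\Gamma$ that is a square at all these primes lies in $N$.

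At each such prime take
$$(d_q,\eta_{1,q},\eta_{2,q})=(q,-q,q).$$
This is a local datum by (3.1), because $b_i\sim\lambda_i$ at $q$. Its symbol is 1. Also $(b_1,\eta_{2,q})_q=\chi(b_1)$ and $(b_2,\eta_{1,q})_q=\chi(b_2)$.

By (I), $b_1$ and $b_2$ are independent in $\Gamma/N$. After adding one more prime of this kind, the enlarged set $\Sigma_1$ therefore satisfies
$$\prod_{v\in\Sigma_1}(\eta_{1,v},\eta_{2,v})_v=\prod_{v\in\Sigma_1}(b_1,\eta_{2,v})_v=\prod_{v\in\Sigma_1}(b_2,\eta_{1,v})_v=1.\tag{4.2}$$

**Step 2: global classes.** Choose $\eta_1\in q_1U_{\Sigma_1}$ with local classes $\eta_{1,v}$ on $\Sigma_1$, where $q_1\notin\Sigma_1$ is prime. Then choose $\eta_2\in q_2U_{\Sigma_1}$ with local classes $\eta_{2,v}$ on $\Sigma_1$ and trivial at $q_1$, where $q_2\notin\Sigma_1\cup\{q_1\}$ is prime.

By (3.2) and reciprocity, $\lambda_ib_i$ is a square at $q_i$. By (4.2) and reciprocity, $b_2$ is a square at $q_1$, and $b_1$ and $\eta_1$ are squares at $q_2$. Put
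$$c_i=(b_i,\eta_i),\qquad d_{q_1}=-\eta_1,\qquad d_{q_2}=\eta_2,\qquad\Sigma=\Sigma_1\cup\{q_1,q_2\}.$$
At $q_i$ the class $c_i$ equals $(\lambda_i,-d_{q_i}^{(i)})$, and the other class is trivial. Let $\mathcal S_i$ be the group (3.7) attached to $\lambda_i$ and $(d_v^{(i)})_{v\in\Sigma}$. We have shown that $c_i\in\mathcal S_i$.

**Step 3: three properties.** Let $B=\langle b_1,b_2,\eta_1,\eta_2\rangle$. We claim:

1. $\prod_{v\in\Sigma}(g,d_v)_v=1$ for all $g\in B$.
2. For each curve and each $\tau\ne0$, we have $\theta_\tau\notin B$.
3. $\mathcal S_i\cap(B\times B)=\langle c_i\rangle$ for $i=1,2$.

For (1), the identities (3.3) and reciprocity give
$$\prod_{v\in\Sigma}(d_v^{(i)},\eta_i)_v=\prod_{v\in\Sigma}(b_i,-d_v^{(i)}\eta_i)_v=\prod_{v\in\Sigma}(b_i,1-\lambda_i)_v=1.$$
Since $\prod_{v\in\Sigma}(g,g')_v=1$ for all $g,g'\in U_\Sigma$, property (1) follows for $g=\eta_i$ and $g=b_i$.

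For (2), $\theta_\tau$ is even at $q_1$ and $q_2$. If it were in $B$, it would lie in $\langle b_1,b_2\rangle$, contrary to (I).

For (3), let $\{i,j\}=\{1,2\}$. Write an element of the intersection as $\xi=\xi_0\,\eta_i^{\tau'}\eta_j^{\tau''}$, where both coordinates of $\xi_0$ lie in $\langle b_1,b_2\rangle$. Put $\tau=\tau'+\tau''$. After multiplying by $c_i$ if necessary, $\tau$ is $(0,0)$ or $(1,0)$.

At a prime $q$ of Step 1, put $e=d_q^{(i)}$. Then $\eta_i\sim-e$ and $\eta_j\sim e$, so the local condition reads
$$\xi_0\,(-1)^{\tau'}e^\tau=\delta_e(\tau).$$
If $\tau=(1,0)$, comparing second coordinates at all these primes gives $1-\lambda_i\in\langle-1,b_1,b_2\rangle N=\Gamma_0$, contrary to (I). So $\tau=0$, and both coordinates of $\xi_0(-1)^{\tau'}$ lie in $N$. By (I), $\xi_0=1$ and $\tau'=0$. Hence $\tau''=0$ and $\xi=1$.

**Step 4: shrinking the groups.** We now enlarge $\Sigma$ by primes $q$ at which every element of $B$ is a square, taking $d_q$ odd. Such an enlargement preserves (1)–(3). We show that if $\dim\mathcal S_i\ge3$, then one or two enlargements lower $\dim\mathcal S_i$.

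The argument works for either choice of $d_q$. By Lemma 3.3 we can always choose $d_q$ so that the dimension of the other group does not increase.

Call $\mathcal S_i$ *degenerate* if $\pi_\tau(\mathcal S_i)\subseteq B$ for some $\tau\ne0$. Put $\bar U=U_\Sigma/B$. By (3), the image of $\mathcal S_i$ in $\bar U\times\bar U$ has dimension at least 2.

*Suppose $\mathcal S_i$ is not degenerate.* We claim that $\varphi(\mathcal S_i)=V$ for some linear form $\varphi$ on $\bar U$. Otherwise, for all $(\beta,\eta),(\beta',\eta')\in\mathcal S_i$, the quadratic form
$$\varphi\mapsto\varphi(\beta)\varphi(\eta')+\varphi(\beta')\varphi(\eta)$$
vanishes identically. A quadratic form over $\mathbb F_2$ is determined by its values, so
$$\bar\beta\cdot\bar\eta'=\bar\beta'\cdot\bar\eta\quad\text{in the polynomial ring }\operatorname{Sym}(\bar U).\tag{4.3}$$
Take two elements with independent images in $\bar U\times\bar U$. If $\bar\beta$ and $\bar\eta$ were independent, unique factorisation would force the second image to be zero or equal to the first. So the first image is $\bar g^\tau$, with $\bar g$ nontrivial and $\tau\neq0$. Applying (4.3) to this element and an arbitrary element of $\mathcal S_i$ gives $\pi_\tau(\mathcal S_i)\subseteq B$, a contradiction.

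Choose $q$ with $\varphi_q=\varphi$. In Lemma 3.3 we have $I=V$ and hence $I'=0$. The dimension drops by 2.

*Suppose $\pi_\tau(\mathcal S_i)\subseteq B$ with $\tau\ne0$.* Every element of $\mathcal S_i$ then has image of the form $\bar g^\tau$. Fix one with $\bar g$ nontrivial. By (2), $\bar\theta_\tau$ is nontrivial too, so there is a linear form $\varphi$ on $\bar U$ with $\varphi(g)=\varphi(\theta_\tau)=1$. Choose $q$ with $\varphi_q=\varphi$. Then $I=\langle\tau\rangle$ and $I'\subseteq\langle\tau\rangle$.

If $I'=0$, the dimension drops. Otherwise the dimension is unchanged, and $\mathcal S_i'$ contains an element $\xi$ with $\pi_\tau(\xi)\sim\theta_\tau$ at $q$. This is a non-square at $q$, so $\pi_\tau(\xi)\notin B$. Also $\mathcal S_i\cap\mathcal S_i'$ has dimension at least 2. By (3) it contains an element with nontrivial image $\bar h^\tau$, and $\pi_{\tau'}$ sends this element outside $B$ for every $\tau'\ne0,\tau$. Thus $\mathcal S_i'$ is not degenerate, and the previous case applies to it.

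After finitely many enlargements, $\dim\mathcal S_1\le2$ and $\dim\mathcal S_2\le2$.

**Step 5: a global twist.** Choose $d\in qU_\Sigma$ with local classes $d_v$ on $\Sigma$, where $q\notin\Sigma$ is prime. By (1) and reciprocity, every element of $B$ is a square at $q$.

Let $E_i=E(\lambda_i,d^{(i)})$. Its 2-Selmer group is obtained from $\mathcal S_i$ by adjoining $q$. So it contains $c_i$, and it has dimension at most 4 by Lemma 3.3. Since
$$\dim\operatorname{Sel}_2(E_i)=2+\operatorname{rank}E_i(\mathbb Q)+\dim\mathrm{Sha}(E_i)[2],$$
we get $r_2(E_i)\le2$. By reciprocity,
$$\prod_{p\notin\Sigma_0}W_p(E_i)=\prod_{p\notin\Sigma_0}(-1,d^{(i)})_p=\prod_{v\in\Sigma_0}(-1,d^{(i)})_v.$$
Thus (4.1) says that $W(E_i)=-1$, and (E1) gives $r_2(E_i)=1$. By (E3), the rank is 1 and $\mathrm{Sha}(E_i)$ is finite. Then $\dim\mathrm{Sha}(E_i)[2]\le1$, so $\mathrm{Sha}(E_i)[2]=0$ by (E2).

Hence $c_i$ is the image of a rational point of $E_i$. As $c_i$ is nontrivial and even at $q$, it is not one of the classes (3.1). So this point is $(X,Y)$ with $Y\ne0$ and $X\sim b_i$. Put $e=d^{(i)}$. There is $u_i\in\mathbb Q$ with $u_i^2=b_i(X-\lambda_ie)/(X-e)$, and
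$$f_i(u_i)=\frac{b_i^3(1-\lambda_i)^2\,eX}{(X-e)^2}\sim e.$$
Therefore $-f_1(u_1)f_2(u_2)$ is a square. ∎

## 5. Proofs of Theorems C and A

### Proof of Theorem C

Take
$$\lambda_1=1-2/t^2,\qquad b_1=b,\qquad\lambda_2=-96,\qquad b_2=c.$$
Then $1-\lambda_1\sim2$ and $1-\lambda_2=97$. After rescaling $z$, equation (1.1) is the surface $\mathcal X$. The constants have the following properties.

* $b$ is a square at $\infty,2,3,97$, and $c$ is a square at $3,97$.
* At each $\ell\in\{5,7,19\}$, both $97$ and $\lambda_1$ are non-square units.
* $\prod_{\ell\mid c}\left(\frac b\ell\right)=-1$. Indeed, 73 is a non-residue modulo 5 and 7 and a residue modulo 19, while 193 is a non-residue modulo 5 and a residue modulo 7.
* $v_p(\lambda_1)=1$ for $p=73,97,193$, because $32^2-2=14\cdot73$, $14^2-2=2\cdot97$ and $52^2-2=14\cdot193$.
* $v_2(\lambda_1)$ is odd, and $\lambda_1\equiv-1\pmod 3$.

**Condition (I).** Among $-1,b,c,\lambda_1,\lambda_2$, only $\lambda_2$ is odd at 3, only $c$ is odd at 5, and only $\lambda_1$ is odd at 97. So the five classes are independent. If $2\in\Gamma_0$, then $2\in\langle-1,b\rangle$, which is false. If $97\in\Gamma_0$, then $97\in\lambda_1\langle-1,b\rangle$, which the 2-adic valuation excludes.

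**The symbols.** Consider any local datum $(d,\eta_1,\eta_2)$ at $v$, and let $s_1,s_2$ be as in (3.5). Let $\{i,j\}=\{1,2\}$. If $(\lambda_j,b_j)$ is rigid at $v$, then $\eta_j\in\{1,d^{(i)}\}$. By (3.3), the symbol is then either $1$ or $(b_i,1-\lambda_i)_v$.

*Case 1: $v\in\{\infty,2,3\}$.* The second pair is rigid and $b$ is a square. The symbol is 1.

*Case 2: $v=97$.* The first pair is rigid and $c$ is a square. The symbol is 1.

*Case 3: $v=\ell$ divides $c$.* Since $c$ is odd at $\ell$, (3.6) shows that $s_2$ is a unit. So $d\sim-cs_2$ is odd, and hence $s_1\sim bd$ is odd. By (3.6), $(b,\eta_1)$ is $(1,1)$ or $(\lambda_1,-d)$. As $\lambda_1$ is a non-square, the first alternative holds exactly when $b$ is a square. In the second, the symbol is $(-d,\eta_2)_\ell=(c,97)_\ell=-1$. So the symbol is $\left(\frac b\ell\right)$.

*Case 4: $v=p$ is any other prime with $v_p(t)\ge0$.* The second pair is tame. If $v_p(t^2-2)>0$, which includes the case $p\mid b$, the first pair is rigid. Otherwise it is tame by Lemma 3.2(b). If $d$ is even, then $\eta_1$ and $\eta_2$ are even. If $d$ is odd, then $\eta_1\in\{1,-d\}$ and $\eta_2\in\{1,d\}$. Either way the symbol is 1.

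*Case 5: $v_p(t)<0$ and $\left(\frac bp\right)=-1$.* Here $\lambda_1$ is a square unit. By (3.6), $s_1$ is a unit, so $d$ is even. The second pair is tame, so $\eta_2$ is even. By (3.2), $(b,2\eta_1)_p=1$, so $\eta_1$ is even. The symbol is 1.

**Necessity.** If no prime in the denominator of $t$ has $\left(\frac bp\right)=1$, these cases cover all places. The product of the symbols is then always $-1$. By Theorem 4.1(a), there is no rational point.

**Sufficiency.** Suppose $v_{p_0}(t)<0$ and $\left(\frac b{p_0}\right)=1$. Choose local data on $\Sigma_0$ as follows.

* At $\infty$, $2$ and the primes dividing $c$, we have $b\sim1$ or $b\sim\lambda_1$. So (3.1) gives a local datum with $d_v=-c$.
* At 3 and 97, take $\eta_1=\eta_2=1$ and let $d_v$ be a unit, to be specified below.
* At $p_0$, take $d_{p_0}=1$. For $X=1+p_0$ we have $X\sim1$, $X-1=p_0$ and $X-\lambda_1=p_0+2/t^2\sim p_0$. Hence $(b,p_0)\in L_{p_0}(\lambda_1,1)$. Take $\eta_1=p_0$ and let $\eta_2$ be a non-square unit. The symbol is $-1$.
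* At every other $p\in\Sigma_0$, take $d_p=b$ if $p\nmid b$, and $d_p=\lambda_1b$ if $p\mid b$. Then (3.1) supplies $\eta_1$. Since $d_p$ is even, we may take $\eta_2=1$. The symbol is 1.

By Cases 1–3, the product of all these symbols is $(-1)(-1)=1$.

It remains to arrange (4.1). The first curve has multiplicative reduction at 97. Multiplying $d_{97}$ by a non-square unit therefore reverses its sign in (4.1), and we make that sign $-1$. At 3, the first curve has good reduction and the second has multiplicative reduction. So $d_3$ can be chosen to make the second sign $-1$ without changing the first. Theorem 4.1(b) gives a rational point. ∎

### Proof of Theorem A

Fix an admissible integer $t_0$, and put
$$t(x)=t_0+2\cdot3\cdot5\cdot7\cdot19\cdot(73\cdot97\cdot193)^2\,x.$$
We claim that $x\notin\mathbb Z$ if and only if at least one of the following holds:

1. $v_p(x)<0$ for some $p\in\mathcal P$;
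2. for one of the three pairs $(b,c)$, equation (1.1) with $t=t(x)$ has a rational solution.

If $x\in\mathbb Z$, then $t(x)$ is an admissible integer, and both conditions fail. If $x\notin\mathbb Z$ and (1) fails, then $t(x)$ is admissible and has a prime $p\notin\mathcal P$ in its denominator. At least one of $73$, $193$ and $73\cdot193$ is a square modulo $p$. So (2) holds by Theorem C.

By (D2), $\mathbb Q\setminus\mathbb Z$ is an $\exists_3$-set. Apply (D1) and clear denominators. ∎

## 6. Four quantifiers over every global field

Let $K$ be a global field. For $a\in K$ with $aD\neq0$, where $D=1+4a$, put
$$n_a(s)=s^2-s-a,\qquad L_a=K[s]/(n_a),\qquad H_a(r)=\frac{D^3}{a^3\,n_a(r)}.$$
The norm form of $L_a$ is $y_1^2-y_1y_2-ay_2^2$. A *norm at $v$* is a nonzero value of this form over $K_v$. The norms at $v$ form an open subgroup of index at most 2.

If $L_a$ is a field, class field theory gives the following facts. An element of $K^\times$ fails to be a norm at a finite, even number of places. If that number is zero, it is a global norm. Every finite set of non-split places of even cardinality occurs in this way.

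### Three lemmas

**Lemma 6.1.** *Let $v$ be a finite place such that $n_a$ has no root in $K_v$. Call $v$* regular *if $a$ and $D$ are units at $v$. Let $s\in K_v$.*

(a) *If $v$ is not regular, then $n_a(s)-h$ is a norm at $v$ whenever $h$ is a sum of terms $\pm H_a(r)$ with $r\in K_v$.*

(b) *If $v$ is regular, the norms at $v$ are the elements of even valuation, and $v(n_a(s))=\min(0,2v(s))$. In particular $n_a(s)-h$ is a norm if $v(h)>0$. Also $H_a(r)$ is a unit if $v(r)\ge0$, and has valuation at least 2 if $v(r)<0$.*

*Proof.* In case (b), the reduction of $n_a$ is separable, and it is irreducible by Hensel's lemma. All the assertions follow.

For (a), Hensel's lemma gives $|a|\ge1$. It also gives $|n_a(s)|\ge|D|$ for every $s$. Indeed, otherwise $(2s-1)^2=D+4n_a(s)$ would imply $|n_a(s)|<|n_a'(s)|^2$, and $n_a$ would have a root.

Since $v$ is not regular, $|D|<|a|^2$. Therefore $|h|\le|D|^2/|a|^3<|D/a|$, and
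$$n_a(s)-h=n_a(s)(1+\epsilon)\quad\text{with }|a\epsilon|<1.$$
By Hensel's lemma there is $Z\in K_v$ with $Z-a\epsilon Z^2=1$. The norm form takes the value $1+\epsilon$ at $(1,-\epsilon Z)$ and the value $n_a(s)$ at $(s,1)$. ∎

**Lemma 6.2.** *There is an absolute constant $q_0\geq3$ with the following property. Let $k$ be a finite field with $|k|>q_0$. Let $\sigma=\pm1$, let $\alpha,\beta,r\in k$, and put $\mu=r^2-r$. Assume*
$$\beta\,\mu\,(1+4\mu)(1+4\alpha)(\mu-\alpha)\ne0.$$
*Then there is $z\in k$ such that, for $a=\alpha+\beta z^2$, the polynomial $n_a$ is irreducible over $k$ and $n_a-\sigma H_a(r)$ has two distinct roots in $k$.*

*Proof.* Regard $z$ as a variable. The two polynomials define double covers of the $z$-line. Note that $H_a(r)=D^3/(a^3(\mu-a))$.

In odd characteristic, the covers are given by $\sqrt D$ and $\sqrt{D+4\sigma H_a(r)}$. The polynomial $D$ has two simple zeros. At the points where $a=\mu$, it is nonzero and $H_a(r)$ has simple poles.

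In characteristic 2, write $a=y^2$ with $y$ linear in $z$. The covers are the Artin–Schreier covers defined by $y$ and by $y+1/(y^3(\sqrt\mu+y))$.

In both cases the first cover is geometrically nontrivial and unramified where $a=\mu$, while the second is ramified there. Their compositum is thus a geometrically irreducible $(\mathbb Z/2)^2$-cover of absolutely bounded genus. By the Chebotarev theorem with Weil's bound, each Frobenius element occurs for $|k|/4+O(\sqrt{|k|})$ values $z\in k$. Take the element that is nontrivial on the first cover and trivial on the second. Discard the boundedly many $z$ at which a denominator or discriminant vanishes. ∎

For number fields, the next lemma follows from work of Colliot-Thélène, Coray and Sansuc [CCS]. To cover all characteristics, we give a proof using Salberger's device [Sa].

We use two theorems on quadratic forms over an arbitrary field $k$ [EKM, §§17–18]. By Springer's theorem, an anisotropic form stays anisotropic over extensions of odd degree. By the Amer–Brumer theorem, two forms $Q_1,Q_2$ have a common nontrivial zero over $k$ if and only if $Q_1+TQ_2$ is isotropic over $k(T)$. Thus a common nontrivial zero over an extension of odd degree implies one over $k$.

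**Lemma 6.3.** *Let $L/K$ be a separable quadratic field extension in which all archimedean places split. Let $f,g\in K[s]$ be coprime, separable, irreducible quadratics, and suppose the leading coefficient of $f$ is not a norm from $L$. Suppose that for every place $v$ there is $s_v\in K_v$ such that $f(s_v)$ and $g(s_v)$ are norms at $v$. Then there is $s\in K$ such that $f(s)$ and $g(s)$ are norms from $L^\times$.*

*Proof.* Choose a finite set of places $T$ containing the archimedean places, the ramified places, a finite split place and a non-split place. Enlarge it so that $f,g\in\mathcal O_T[s]$ have unit leading coefficients, discriminants and resultant. Let $T'\subsetneq T$ be the set of non-split places in $T$. For $v\in T'$, choose a monic $R_v\in K_v[s]$ of degree 5 with five distinct roots in $K_v$ close to $s_v$.

The ring $A_f=\mathcal O_T[s]/(f)$ is the ring of $T$-integers of the global field $K[s]/(f)$. By Dirichlet's theorem for ray classes, it has a prime element $\rho_f$ that is arbitrarily close to $R_v\bmod f$ for all $v\in T'$. Choose $\rho_g\in A_g$ in the same way.

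By the Chinese remainder theorem, there is $R_0\in\mathcal O_T[s]$ of degree at most 3 with residues $\rho_f$ and $\rho_g$. Let $P$ be the monic scalar multiple of $fg$. By strong approximation there is $\gamma\in\mathcal O_T$ such that
$$R=R_0+(s+\gamma)P$$
is close to $R_v$ for all $v\in T'$. Then $R$ splits over each such $K_v$ with simple roots, and $f$ and $g$ take norm values at these roots.

Let $R_1\in\mathcal O_T[s]$ be a monic irreducible factor of $R$ of odd degree. Let $\omega$ be a root of $R_1$, and put $M=K(\omega)$. Then $f(\omega)$ is a local norm for $LM/M$ at all places above $T$.

The ring $\mathcal O_T[\omega]/(f(\omega))\cong A_f/(R_1)$ is a quotient of the field $A_f/(\rho_f)$. So $f(\omega)$ is a unit or generates a maximal ideal of $\mathcal O_T[\omega]$. In the latter case, the localisation at that ideal is a discrete valuation ring. Hence $f(\omega)$ is a non-unit at no more than one place of $M$ outside $T$.

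It follows that $f(\omega)$ is a local norm at all places but at most one. It is therefore a global norm. The same holds for $g(\omega)$.

Let $f^*,g^*$ be the homogenisations of $f,g$. The two quadratic forms
$$N_{L/K}(\mathbf y)-f^*(s_0,s_1),\qquad N_{L/K}(\mathbf y')-g^*(s_0,s_1)$$
have a common nontrivial zero over $M$, and hence over $K$. The norm form is anisotropic, so $(s_0,s_1)\ne(0,0)$. By irreducibility, $f^*$ and $g^*$ are nonzero there. The point $(s_0:s_1)$ is not at infinity, by the hypothesis on the leading coefficient. ∎

### Proof of Theorem B

**The constants.** Choose distinct finite places $v_1,v_2\notin S$ whose residue fields have more than $q_0$ elements. Choose $t_0\in K$ integral at both, with $t_0(t_0-1)(2t_0-1)$ a unit at both. By Lemma 6.2 with $\alpha=0$, $\beta=1$, and weak approximation, there is $a_0\in K$, integral at $v_1$ and $v_2$, such that:

* $1+4a_0$ is positive at all real places;
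* $n_{a_0}$ is irreducible modulo $v_1$ and modulo $v_2$;
* $n_{a_0}-H_{a_0}(t_0)$ has a simple root modulo $v_1$;
* $n_{a_0}+H_{a_0}(t_0)$ has a simple root modulo $v_2$.

Choose $e\in K^\times$ that fails to be a norm from $L_{a_0}$ exactly at $v_1$ and $v_2$. The real places split in $L_{a_0}$, so after multiplying by a global norm we may assume that $e$ is negative at all real places.

Choose $\varpi\in K^\times$ with $v_1(\varpi),v_2(\varpi)>0$. Finally choose $\kappa\in K$ with $\kappa\equiv t_0\pmod{v_1}$, having a pole at $v_2$, at every place of $S$, and at every pole of $t_0$ or $\varpi$.

**The formula.** For $x,z\in K$ put
$$t=t_0+\varpi x,\qquad a=a_0-(1+4a_0)ez^2,$$
$$f(s)=n_a(s)-H_a(\kappa),\qquad g(s)=f(s)+H_a(t).$$
Let $\Phi(x)$ say that there are $z,s,y_1,y_2\in K$ with $aD\,n_a(\kappa)\,n_a(t)\ne0$ and
$$y_1^2-y_1y_2-ay_2^2=e\,f(s)\,g(s)\ne0.$$
This defines an $\exists_4$-set.

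Whenever $aD\ne0$, the element $e$ fails to be a norm from $L_a$ exactly at $v_1$ and $v_2$. In characteristic different from 2, this follows from $D=(1+4a_0)(1-4ez^2)$ and $(1-4ez^2,e)_v=1$. In characteristic 2, the norm residue symbol is additive in $a=a_0+ez^2$, and for $z\neq0$ the element $e$ is the value of the norm form of $L_{ez^2}$ at $(0,1/z)$. In particular $L_a$ is a field. All real places split in it, since $D$ is positive there.

**If $x\in\mathcal O_S$, then $\Phi(x)$ fails.** Suppose there is a solution.

At $v_1$ we have $t\equiv\kappa$. If $v_1$ is regular, this gives $v_1(H_a(\kappa)-H_a(t))>0$. So in either case of Lemma 6.1, $g(s)$ is a norm at $v_1$. Since $e$ is not a norm there, $f(s)$ is not a norm at $v_1$.

Let $v\ne v_1$ be any other non-split place. If $v$ is not regular, or if $v(\kappa)<0$, then $f(s)$ is a norm by Lemma 6.1.

Otherwise $v\notin S\cup\{v_2\}$, both $t$ and $\kappa$ are integral at $v$, and $e$ is a norm at $v$. So $v(f(s)g(s))$ is even. If $v(s)<0$, then $v(f(s))=2v(s)$. If $v(s)\ge0$, then $f(s)$ and $g(s)$ are integral and differ by the unit $H_a(t)$, so one of them is a unit. In both cases $v(f(s))$ is even.

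Thus $f(s)$ fails to be a norm at exactly one place, which is impossible.

**Poles make $\Phi$ true.** Let $S'\supseteq S\cup\{v_1,v_2\}$ be a finite set of finite places such that, outside $S'$:

* the residue fields have more than $q_0$ elements;
* $t_0$, $a_0$ and $\kappa$ are integral;
* the nonzero elements $\varpi$, $e$, $1+4a_0$, $\kappa(\kappa-1)(2\kappa-1)$ and $n_{a_0}(\kappa)$ are units.

Suppose $x$ is integral at $v_1$ and $v_2$ and has a pole at a finite place $v_3\notin S'$. We show that $\Phi(x)$ holds.

By Lemma 6.2 and weak approximation, choose $z$ so that $a\equiv a_0$ modulo $v_1$ and $v_2$, and so that modulo $v_3$ the polynomial $n_a$ is irreducible and $f$ has a simple root. All three places are then regular. Choose $\nu\in K^\times$ that fails to be a norm from $L_a$ exactly at $v_1$ and $v_3$. We check the local hypothesis of Lemma 6.3 for $\nu f$ and $e\nu g$.

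* At $v_1$, every value of $g$ is a norm. The reduction of $f$ has a simple root, so choose $s$ with $v_1(f(s))=1$.
* At $v_2$, every value of $f$ is a norm. The reduction of $g$ is that of $n_{a_0}+H_{a_0}(t_0)$, so choose $s$ with $v_2(g(s))=1$.
* At $v_3$, choose $s$ with $v_3(f(s))=1$. Since $t$ has a pole, $v_3(H_a(t))\ge2$. Hence $v_3(g(s))=1$ too.
* At every other place, $e$ and $\nu$ are norms. So are $f(s)$ and $g(s)$ when $|s|$ is large.

In each case $\nu f(s)$ and $e\nu g(s)$ are norms.

The polynomial $f$ has no root in $K_{v_2}$, and $g$ has no root in $K_{v_1}$. Both are therefore irreducible. They are separable, and they are coprime because they differ by a nonzero constant. Finally, $\nu$ is not a global norm. Lemma 6.3 gives $s\in K$ for which $\nu f(s)$ and $e\nu g(s)$ are global norms. Then so is $ef(s)g(s)$, and $\Phi(x)$ holds.

**Conclusion.** We have shown that
$$K\setminus\mathcal O_S=\{x:\Phi(x)\}\ \cup\bigcup_{v\in S'\setminus S}\{x:v(x)<0\}.$$
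By (D2) this is an $\exists_4$-set, and (D1) finishes the proof. ∎

## 7. Undecidability

Daans [Da2] showed that the $\forall_9\exists_{10}$-theory of $\mathbb Q$ is undecidable, and Sun [Su2] improved this to $\forall_9\exists_7$.

**Corollary 7.1.** *The $\forall_9\exists_3$-theory of $\mathbb Q$ is undecidable. Also, if Hilbert's tenth problem over $\mathbb Z$ is undecidable in $n$ unknowns, then the $\forall_n\exists_3$-theory of $\mathbb Q$ is undecidable.*

*Proof.* A polynomial $P$ has no zero in $\mathbb Z^n$ if and only if
$$\forall y\in\mathbb Q^n\quad\bigl(P(y)\ne0\ \vee\ y_1\notin\mathbb Z\ \vee\dots\vee\ y_n\notin\mathbb Z\bigr).$$
By Theorem A, the condition in parentheses defines an $\exists_3$-set, effectively in $P$. This proves the second assertion.

By [Su1, Theorem 1.1], solubility in $\mathbb Z^8\times\mathbb N$ is undecidable. For the first assertion, take $n=9$ and add the disjunct $y_9<0$. It also defines an $\exists_3$-set, since a nonzero rational $y$ is negative if and only if $-y$ or $-2y$ is a sum of three rational squares. ∎

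A result of Sun and Xie, reported in [Su3], allows $n=5$. It then follows that the $\forall_5\exists_3$-theory of $\mathbb Q$ is undecidable.
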